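\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{claim}{Claim}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\grid}{[\tfrac1\Upsilon]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The optimal sample complexity of likelihood-based phylogeny inference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximum likelihood (ML) is the standard method for inferring an evolutionary
tree from molecular sequences. Consider the $r$-state symmetric model on a
binary tree with $n$ leaves and discretized branch lengths at most $g$. Roch and
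Sly proved that ML needs $O(\log n)$ sites if $g$ is below the Kesten--Stigum
threshold $g^*=\ln\sqrt2$, and polynomially many sites otherwise.

We determine the requirement up to constant factors for every $r$ and every $g$,
and show that no method does better. It is $\Theta(\log n)$ exactly when root
reconstruction is possible, a range which extends beyond $g^*$ for $r\ge5$.
Outside this range it is $\Theta(n^{2(g/g^*-1)})$ if $g>g^*$. At $g=g^*$ it is
$\Theta(\log^3n)$ for two or three states and $\Theta(\log^2n)$ for four.

We also remove the discretization when $g$ is below a constant depending only
on $r$. In that case ordinary ML, with no constraint on the branch lengths,
recovers the tree from $O(\log n)$ sites.
\end{abstract}

\section{Introduction}

\paragraph{Background}
The evolutionary tree of a group of species is usually inferred from aligned
sequences, whose sites are modeled as independent samples of a Markov process
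on the tree. The \emph{sequence-length requirement} of a method is the number
of sites it needs to recover a tree with $n$ leaves. Steel~\cite{Ste01}
conjectured that the best possible requirement is governed by the \emph{root
reconstruction problem}, which asks whether the leaves of a deep, known tree
retain information about the state at its root.

Let $g$ be the largest branch length allowed. Root reconstruction is possible
when $g<g^*=\ln\sqrt2$~\cite{KS66}, and in this range specially designed
algorithms recover the tree from $O(\log n)$
sites~\cite{Mos04,DMR11,Roc10,MHR13}. For maximum likelihood
(ML)~\cite{Fel81}, the method used in practice, the first bounds were
exponential in $n$~\cite{SS02}. Roch and Sly~\cite{RS17} improved them to
$O(\log n)$ for $g<g^*$ and to an unspecified polynomial for $g\ge g^*$. They
assume that both the true and the fitted branch lengths lie on a grid. Their
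theorem leaves open whether $g^*$ is the right threshold for larger alphabets,
what the requirement is at and above the threshold, and whether the grid is
needed.

\paragraph{Overview of main results and techniques}
Theorem~\ref{thm:main} answers the first two questions for the $r$-state
symmetric model. For every $r$ and $g$ it gives the order of the requirement of
ML, with a matching lower bound for all methods. The requirement is logarithmic
if and only if root reconstruction is possible. For $r\ge5$ the root
reconstruction threshold is strictly larger than $g^*$~\cite{Sly11}, and
Mossel~\cite{Mos04} and Mossel, Roch and Sly~\cite{MRS11} asked which of the two
thresholds governs phylogenetic reconstruction. For discretized lengths the
answer is the root reconstruction threshold. Beyond it the requirement is of
order
\[
n^{2\gamma},\qquad\text{where}\quad \gamma=g/g^*-1 .
\]
In particular, for $r\ge5$ the exponent jumps at the transition.

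Theorem~\ref{thm:real} answers the third question for short branches. If
$g\le g_0(r)$, then ML over all trees and all lengths in $[0,\infty]$ succeeds
with $O(\log n)$ sites. The constant $g_0(r)$ does not depend on the shortest
branch length. We do not prove this for $g$ between $g_0(r)$ and the threshold,
where the third question remains open.

As in~\cite{RS17}, we build tests that separate the true tree from each
competitor and then take a union bound. The tests there use pruned subtrees
which may overlap. We show that it is enough to use entire clades common to the
two trees. These never overlap and lose no information about their roots, so we
can work with the optimal root estimator at every branch length. Without a grid
there are too many competitors for a union bound. We then use the likelihood
equations to show that the fitted lengths are accurate away from the places
where the ML tree is wrong, and we enumerate only what happens near those
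places.

\paragraph{Further related work}
Polynomial upper bounds for all $g$ go back to Erd\H{o}s et al.~\cite{ESSW99}.
For two states, balanced trees and $g>g^*$, Mossel~\cite{Mos04} placed the
optimal requirement between $n^{\gamma-o(1)}$ and $n^{4\gamma+o(1)}$. Mossel,
Roch and Sly~\cite{MRS11} proved a lower bound $n^{\Omega(1)}$ above the root
reconstruction threshold for general reversible models. They also gave, for
each $g<\ln2$ and all sufficiently large $r$, an algorithm using $O(\log n)$
sites.

Clancy, Lyu and Roch~\cite{CLR25a,CLR25b}, in part with Sly~\cite{CLRS25},
studied the likelihood on a \emph{known} topology, for two states and short
branches of comparable lengths. They showed that root posteriors are
insensitive to the lengths and that the expected Hessian is dominated by its
diagonal, and they obtained polynomial sample bounds for estimating the lengths
on balanced trees. Propositions~\ref{prop:infl} and~\ref{prop:fisher} are
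estimates of the same kind, for all $r$ and with no restriction on the ratio of
the lengths. The reduction in Section~\ref{sec:comb} is a weighted form of the
subtree and chain reductions of Allen and Steel~\cite{AS01}. The expansions in
Lemma~\ref{lem:decay} follow the method of~\cite{Sly11,MSS23}. We do not address
the computation of the ML tree, which is NP-hard in the worst
case~\cite{Roc06}.

\paragraph{Organization}
Section~\ref{sec:def} states the results and outlines the proofs.
Section~\ref{sec:tests} constructs the tests, and Section~\ref{sec:comb} contains
the combinatorial part. Theorems~\ref{thm:main} and~\ref{thm:real} are proved in
Sections~\ref{sec:grid} and~\ref{sec:real}. The appendix contains three lemmas on
root reconstruction.

\section{Definitions, Results, and Proof Sketch}\label{sec:def}

\subsection{Basic definitions}

\paragraph{Phylogenies}
A \emph{phylogeny} is an unrooted tree with leaves labeled $1,\dots,n$, internal
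vertices of degree $3$, and edge lengths $w_e\in(0,\infty)$. Its \emph{topology}
is the leaf-labeled tree without the lengths. Let $\Y_{f,g}$ be the set of
phylogenies with all lengths in $[f,g]$, and let $\Y_{f,g}\grid$ be the subset in
which all lengths are multiples of $1/\Upsilon$. A \emph{cherry} is a pair of
leaves with a common neighbor.

Deleting an edge splits a phylogeny into two \emph{clades}. The deleted edge is
their \emph{stem}, and each clade is rooted at its endpoint of the stem. A clade
is either a leaf or has two \emph{child clades}.

\paragraph{Substitution model}
Fix $r\ge2$ and put $\theta_e=e^{-w_e}$ and $p_e=(1-\theta_e)/r$. An arbitrary
root receives a uniform state in $\mathbb Z_r$. Along each edge $e$ we add an
independent \emph{increment}, which is $0$ with probability $\theta_e$ and
uniform otherwise. The transition matrix $P_e$ thus has off-diagonal entries
$p_e$. We write $\sigma_v$ for the state at $v$ and $\mu_T$ for the law of the
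leaf states. The model does not depend on the root and is invariant under
permutations of the states.

\paragraph{Root reconstruction}
For functions on $\mathbb Z_r$ let $\ip ab=\frac1r\sum_sa(s)b(s)$, with norm
$\|\cdot\|$. For a rooted tree $x$ with root state $\sigma_x$, define the
\emph{centered posterior} and the \emph{signal} by
\[
Z_x(s)=r\,\P[\sigma_x=s\mid\text{leaf states of }x]-1,
\qquad m(x)=\frac{\E\|Z_x\|^2}{r-1}\in(0,1].
\]
By symmetry $\E Z_x=0$, and $\E[\ip\xi{Z_x}Z_x]=m(x)\xi$ whenever
$\ip\xi1=0$. Let $m_h$ be the signal of the complete binary tree of height $h$
with all lengths $g$. This sequence is nonincreasing. We call $g$
\emph{solvable} if $\lim_hm_h>0$.

\paragraph{Maximum likelihood estimation}
The data are $k$ independent samples $\sigma^1,\dots,\sigma^k$ from $\mu_{T^0}$,
where $T^0$ is unknown and has lengths $w^0$. The log-likelihood of $T$ is
$\LL(T)=\sum_i\log\mu_T(\sigma^i)$. An ML estimator returns the topology of a
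maximizer of $\LL$ over a given search space, with ties broken arbitrarily. Fix
$\delta\in(0,1/2)$. The \emph{sequence-length requirement} $k_0(\Psi,n)$ of an
estimator $\Psi$ on a class of phylogenies is the least $k$ for which $\Psi$
returns the correct topology with probability at least $1-\delta$, for every
$T^0$ in the class with $n$ leaves.

Positive constants $c,C$ may change from line to line. They may depend on the
fixed parameters, but never on $n$, $k$ or the trees. Constants written $C_r$
depend only on $r$.

\subsection{Main results}

\begin{theorem}[Optimal sequence-length requirement]\label{thm:main}
Let $r\ge2$, and let $f\le g\le G$ be positive multiples of $1/\Upsilon$. Let
$\Psi^{\rm ML}$ maximize the likelihood over $\Y_{f,G}\grid$. On the class
$\Y_{f,g}\grid$, as $n\to\infty$,
\[
k_0(\Psi^{\rm ML},n)\asymp\min_\Psi k_0(\Psi,n)\asymp
\begin{cases}
\log n&\text{if $g$ is solvable},\\
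\log^3n&\text{if $g=g^*$ is not solvable and $r\le3$},\\
\log^2n&\text{if $g=g^*$ is not solvable and $r=4$},\\
n^{2(g/g^*-1)}&\text{if $g>g^*$ is not solvable}.
\end{cases}
\]
\end{theorem}

The estimator of~\cite{RS17} is the case $G=g$. The four cases are exhaustive,
since every $g<g^*$ is solvable~\cite{KS66}, and so is $g^*$ when
$r\ge5$~\cite{Sly11}. For $r\le4$, the value $g$ is solvable exactly when
$g<g^*$. This is classical for $r=2$~\cite{BRZ95}, and is shown for $r=3,4$ in
the recent preprints~\cite{OAI3,OAI4}. These results identify which case
applies, and our proof does not use them.

\begin{theorem}[Unconstrained ML for short branches]\label{thm:real}
For every $r\ge2$ there is $g_0(r)>0$ with the following property. For all
$0<f\le g\le g_0(r)$ and $\delta>0$ there is $\kappa$ such that, if
$T^0\in\Y_{f,g}$ and $k\ge\kappa\log n$, then with probability at least
$1-\delta$ every maximizer of $\LL$ over all topologies and all lengths in
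$[0,\infty]$ has the topology of $T^0$. The same holds with $[0,\infty]$ replaced
by any closed subinterval containing $[f,g]$.
\end{theorem}

The order $\log n$ is optimal by Proposition~\ref{prop:lower} below.

\subsection{Proof overview}

\paragraph{The union bound}
Let $B(T^0,T)=-\log\sum_\sigma\sqrt{\mu_{T^0}(\sigma)\mu_T(\sigma)}$. The sum is
the \emph{affinity} of the two laws. It can only increase when the leaf states
are replaced by a possibly randomized function of them. Markov's inequality
gives
\begin{equation}\label{eq:markov}
\P[\LL(T)\ge\LL(T^0)-t]\le e^{t/2-kB(T^0,T)}.
\end{equation}
Given a competitor $T$, we contract each maximal clade that it shares with $T^0$
to a single \emph{tip}. Let $\Delta$ be the number of tips near which the two
contracted trees differ. There are $n^{O(\Delta)}$ competitors on the grid with
a given $\Delta$. We show that $B(T^0,T)\ge c\sum_im(x_i)m(y_i)$, where the sum
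has $\Omega(\Delta)$ terms and runs over disjoint pairs of tips. This gives the
first three cases of Theorem~\ref{thm:main}. In the fourth case we avoid a
logarithmic loss by showing that few clades have a weak signal.

\paragraph{Real branch lengths}
For short branches the Fisher information matrix is diagonally dominant after
rescaling. A maximum principle then shows that the errors in the fitted lengths
decay geometrically, down to the sampling noise, away from the $O(\Delta)$
places where the ML tree is wrong. The comparison between the ML tree and a
repaired version of it therefore depends, up to a small error, on $O(\Delta)$
real parameters. A net for these parameters is small enough
for~\eqref{eq:markov}.

\section{Distinguishing between leaf distributions}\label{sec:tests}

\subsection{Definitions}

Fix $0<\eps\le f/2$. Let $T^0$ have all lengths at least $f$, and let $T$ be any
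phylogeny. Suppose that the leaves are partitioned into at least four sets, each
of which is the leaf set of a clade in both trees. Replacing these clades by
their roots gives the \emph{reduced trees} $\bar T^0$ and $\bar T$. We call their
leaves \emph{tips} and identify a tip with its clade in $T^0$. Let $\dd^0$ and
$\dd$ be the path-length metrics of the reduced trees.

\begin{definition}[Discordant pairs]
Let $R\ge f$. A pair of tips $\{x,y\}$ is \emph{$R$-discordant} if
\[
\min\{\dd^0(x,y),\dd(x,y)\}\le R
\quad\text{and}\quad|\dd^0(x,y)-\dd(x,y)|>\eps/3 .
\]
The set of tips that belong to such a pair is denoted by $S_R$.
\end{definition}

Put $L(R)=R+\log\frac3{1-e^{-\eps/3}}$. Every $R$-discordant pair satisfies
\begin{equation}\label{eq:gap}
|e^{-\dd^0(x,y)}-e^{-\dd(x,y)}|\ge3e^{-L(R)}.
\end{equation}

\subsection{Batteries}

The next definition is a simplified form of the batteries of~\cite{RS17}. The
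use of a long stretch of edges to decouple distant pairs also comes from that
paper.

\begin{definition}[Battery]
An \emph{$R$-battery} is a family of disjoint $R$-discordant pairs such that, in
one reduced tree, the paths joining the pairs are edge-disjoint and, in the
other, tips from different pairs are at distance greater than $4L(R)$.
\end{definition}

\begin{proposition}[Power of a battery]\label{prop:power}
Suppose that each contracted clade is identical in $T^0$ and $T$, lengths
included. Then every $R$-battery $(\{x_i,y_i\})_i$ satisfies
\[
B(T^0,T)\ge\tfrac1{16}e^{-2L(R)}\sum_im(x_i)m(y_i).
\]
\end{proposition}

\begin{proof}
Write $L=L(R)$. For a pair $\{x,y\}$ consider $U=\ip{Z_x}{Z_y}\in[-1,r-1]$. Let
$\nu$ be its law when the two clades are sampled independently. Then $\nu$ has
mean $0$ and second moment $(r-1)m(x)m(y)$.

Given $(\sigma_x,\sigma_y)=(s,s')$, the leaf states of the two clades have
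density $(1+Z_x(s))(1+Z_y(s'))$ with respect to independent sampling. As $U$ is
invariant under permutations of the states, we may average this density over
them. The result is $1+U$ if $s=s'$ and $1-U/(r-1)$ otherwise. So if
$\sigma_x=\sigma_y$ with probability $(1+(r-1)t)/r$, then $U$ has law
$\nu_t=(1+tU)\nu$. The affinity of $\nu_t$ and $\nu_{t'}$ is
\begin{equation}\label{eq:aff}
1-\frac12\int\big(\sqrt{1+tU}-\sqrt{1+t'U}\big)^2d\nu
\le1-\frac{(t-t')^2}{8r}\int U^2d\nu
\le e^{-(t-t')^2m(x)m(y)/16}.
\end{equation}

Let $U_i$ be the statistic of the $i$th pair. It is a function of the increments
in the two clades and on the path between them. The two trees play symmetric
roles in this proof, so assume that the paths are edge-disjoint in $\bar T^0$.
Under $T^0$ the $U_i$ are then independent, with parameters
$t_i^0=e^{-\dd^0(x_i,y_i)}$.

Root $\bar T$ at an internal vertex and measure depth with $\dd$. Let $x_i$ be
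the deeper tip of its pair, and order the pairs by increasing depth of $x_i$. A
tip of an earlier pair is no deeper than $x_i$ and is more than $4L$ away from
it. Their last common ancestor is therefore more than $2L$ above $x_i$.
Condition on the increments in the earlier clades and on their paths to the
root. This determines $U_1,\dots,U_{i-1}$, and the conditional law of $U_i$ is
$\nu_t$ for some $t$.
\begin{itemize}
\item If $\dd(x_i,y_i)\le2L$, no increment between $x_i$ and $y_i$ has been
revealed, so $t=e^{-\dd(x_i,y_i)}$.
\item Otherwise the path from $x_i$ to $y_i$ begins with an unrevealed upward
stretch of length greater than $L$. Then $|t|\le e^{-L}$, and so
$|t-e^{-\dd(x_i,y_i)}|\le2e^{-L}$.
\end{itemize}
In both cases $|t-t_i^0|\ge e^{-L}$ by~\eqref{eq:gap}. The bounds on $t$ persist
when we condition only on $U_1,\dots,U_{i-1}$. The affinity of two joint laws is
at most the product of the suprema of the successive conditional affinities,
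so~\eqref{eq:aff} gives the result.
\end{proof}

\begin{proposition}[Large batteries]\label{prop:select}
For each $R\ge f$ there is an $R'$-battery with at least $c(R)|S_R|$ pairs, where
$R'\in\{R,16L(R)\}$ and $c(R)>0$.
\end{proposition}

\begin{proof}
Let $L=L(R)$, and let constants depend on $R$. Since $\bar T^0$ has lengths at
least $f$, we can color the tips with $C$ colors so that tips of equal color are
at $\dd^0$-distance greater than $4L(16L)$. Let $\mathcal P$ be a maximal family
of disjoint monochromatic pairs at $\dd$-distance at most $8L$.

Take the pairs of the most frequent color in $\mathcal P$, and rematch their tips
so as to minimize the total $\dd$-length. The new paths are edge-disjoint in
$\bar T$, since otherwise an exchange of partners would shorten them. At least
half have length at most $16L$. These form a $16L$-battery with at least
$c|\mathcal P|$ pairs.

Call a tip \emph{free} if it is not covered by $\mathcal P$. By maximality, a
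$\dd$-ball of radius $4L$ contains at most one free tip of each color. So every
tip is within $4L$ of at most $C$ free tips in either metric. It follows that at
least $(|S_R|-C|\mathcal P|)/2$ of the $R$-discordant pairs consist of two free
tips. We can greedily keep a constant fraction of them so that tips of different
pairs are more than $4L$ apart in both metrics. At least half of the kept pairs
have length at most $R$ in the same tree, and these form an $R$-battery. One of
the two batteries has the required size.
\end{proof}

\section{Comparing two trees}\label{sec:comb}

Let $T^0\in\Y_{f,g}$, and let $T$ be any phylogeny with a different topology.

\subsection{Shared clades and the backbone}

A clade of $T^0$ is \emph{shared} if $T$ has a clade with the same rooted
leaf-labeled topology in which corresponding lengths differ by at most $\eps$.
Every leaf is shared. Two clades of a tree are nested, disjoint, or together
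contain all leaves. The last case is impossible for shared clades, because every
split of $T^0$ would then be a split of $T$. Hence the maximal shared clades
partition the leaves. There are at least four of them, since the topologies
differ. From now on the reduced trees refer to this partition.

\begin{definition}[Broken pairs and dirty tips]
Let $x,y$ be tips joined by at most three edges in at least one reduced tree.
The pair is \emph{broken} unless the two paths from $x$ to $y$ have the same
number of edges and corresponding lengths differ by at most $\eps$. A tip is
\emph{dirty} if it belongs to a broken pair and \emph{clean} otherwise. The
number of dirty tips is $\Delta=\Delta(T)$.
\end{definition}

By maximality, every cherry of either reduced tree is broken. So $\Delta\ge4$,
and each reduced tree has at most $\Delta/2$ cherries.

\begin{definition}[Backbone]
The \emph{backbone} $F$ is the subforest of $T^0$ formed by the maximal shared
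clades and by all three-edge paths that join two clean tips. A \emph{terminal} of
a subforest is a vertex of it that is incident with an edge outside it.
\end{definition}

\begin{proposition}[Structure of the backbone]\label{prop:backbone}
\begin{enumerate}
\item[(a)] The same construction in $T$ gives an isomorphic leaf-labeled forest,
with corresponding lengths within $\eps$. We identify it with $F$.
\item[(b)] Each component of $F$ has at most two terminals, and each of $T^0,T$
has at most $C\Delta$ edges outside $F$.
\item[(c)] The tree $T^0$ and the set of dirty tips determine $F$. There are at
most $\Delta^{C\Delta}$ ways to complete $F$ to the graph underlying $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
A clean tip lies in no cherry, so its neighbor is adjacent to no other tip. Two
clean tips are three edges apart in one reduced tree if and only if they are in
the other, and the lengths then match within $\eps$. This proves (a). A component
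of $F$ is a single clade, or a path with one clade hanging from each vertex, so
it has at most two terminals.

In a binary tree there are fewer internal vertices with no adjacent leaf than
there are cherries. So at most $3\Delta/2$ internal vertices of a reduced tree
are not adjacent to a clean tip. Every edge outside $F$ is incident with such a
vertex or with one of its neighbors. This proves (b).

Every internal vertex of $\bar T^0$ lies on a path between two tips that belong
to cherries. Hence the dirty tips determine $\bar T^0$, and therefore $F$. The
rest of $T$ is a graph with at most $C\Delta$ edges on the terminals of $F$ and at
most $C\Delta$ new vertices. This proves (c).
\end{proof}

\subsection{Relating dirty tips and discordant pairs}

\begin{proposition}[Many discordant pairs]\label{prop:disc}
\begin{enumerate}
\item[(a)] There are constants $R$ and $c$, depending only on $f$ and $g$, such
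that $|S_R|\ge c\Delta$.
\item[(b)] If all lengths of $T$ are at most $G$, then for some
$R_\Delta\le C\log\Delta$ every dirty tip is within $\dd^0$-distance
$C\log\Delta$ of $S_{R_\Delta}$.
\end{enumerate}
\end{proposition}

Call an internal vertex of a reduced tree \emph{$\rho$-deep} if one of its three
branches contains no tip within distance $\rho$ of it. The proof has two steps.

\begin{claim}[Local rigidity]\label{cl:rigid}
Let $\rho\ge g$ and $R\ge5\rho$. Every dirty tip is within three edges of a
$\rho$-deep vertex in one of the reduced trees, or within $\dd^0$-distance $6\rho$
of $S_R$.
\end{claim}

\begin{claim}[Few deep vertices]\label{cl:deep}
Let $j\ge3$. If a reduced tree has $N$ edges longer than $b$, then it has at most
$5N+2^{3-j}\Delta$ vertices that are $jb$-deep.
\end{claim}

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
For (b), take $b=\max\{g,G\}$ and $j=4+\lceil\log_2\Delta\rceil$. By
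Claim~\ref{cl:deep} neither reduced tree has a $jb$-deep vertex. Now apply
Claim~\ref{cl:rigid}.

For (a), let $j\ge3$, $b=4jg$, $\rho=jb$ and $R=5\rho$. We first bound the number
$N$ of edges of $\bar T$ longer than $b$. Delete these edges and color the tips
by component, using $q$ colors. A component without tips is incident with at
least three deleted edges, so $N\le2(q-1)$. In $\bar T^0$, give each internal
vertex the color of a nearest tip. At least $q-1$ edges of $\bar T^0$ are then
bichromatic. If such an edge has no $jg$-deep endpoint, the two tips that colored
its endpoints are within $jg$ of it. They are at $\dd^0$-distance at most $3jg$
and at $\dd$-distance greater than $4jg$, so they belong to $S_R$. By
Claim~\ref{cl:deep}, $\bar T^0$ has at most $2^{3-j}\Delta$ vertices that are
$jg$-deep. Hence
\[
N\le6\cdot2^{3-j}\Delta+C(j)|S_R| .
\]
The two claims now give $\Delta\le C'(j)|S_R|+C_02^{-j}\Delta$, where $C_0$ is an
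absolute constant. Choose $j$ with $C_02^{-j}\le1/2$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:rigid}]
Let $\{x,y\}$ be broken, and suppose that neither alternative holds for $x$. Edges
at a vertex that is not $\rho$-deep have length at most $\rho$. So one of the two
paths from $x$ to $y$ has length at most $3\rho$. Since $x\notin S_R$, both have
length at most $4\rho$, and therefore $y\notin S_R$.

Let $v$ be one of the first three interior vertices of either path. Choose a
\emph{witness} $z$, that is, a tip within $\rho$ of $v$ in the branch that leaves
the path. In that tree $z$ is within $5\rho$ of $x$ and $y$. So the three
distances among $x,y,z$ agree in the two trees within $\eps/3$. In particular
$\dd^0(x,z)\le6\rho$ and $z\notin S_R$. Let $v'$ be the median of $x,y,z$ in the
other tree. It is an interior vertex of the other path. The distance from $x$ to
the median is $\frac12(\dd(x,y)+\dd(x,z)-\dd(y,z))$, and likewise for $\dd^0$. So
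the distances from $x$ to $v$ and to $v'$ differ by at most $\eps/2$.

Vertices of $\bar T^0$ are at least $f>\eps$ apart. Hence $v\mapsto v'$ is
strictly increasing from the path in $\bar T^0$ to the path in $\bar T$, and
nondecreasing in the opposite direction. Suppose that $v_1$ precedes $v_2$ in
$\bar T$ and $v_1'=v_2'$. Their witnesses satisfy $\dd(z_1,z_2)\le4\rho$ and
\[
\dd(x,z_2)+\dd(z_1,y)-\dd(x,y)-\dd(z_1,z_2)=0 .
\]
In $\bar T^0$ both witnesses lie in the same branch at $v_1'$, so the same
expression in $\dd^0$ is at least $2f$. This is impossible, because each of the
four terms changes by at most $\eps/3$.

Both maps are thus strictly increasing. One path has at most two interior
vertices, so the two paths have equally many, and the maps match them in order.
Corresponding edge lengths then differ by at most $\eps$. This contradicts the
assumption that the pair is broken.
\end{proof}

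\begin{proof}[Proof of Claim~\ref{cl:deep}]
Root the tree at a tip, and call an edge \emph{long} if it is longer than $b$. An
edge is \emph{$i$-blocked} if no downward path starting with it reaches a tip in
at most $i$ edges without using a long edge. Let $N_i$ count the $i$-blocked
edges.

A $2$-blocked edge is long, has a long child edge, or ends at an internal vertex
with no tip among its children. So $N_2\le2N+\Delta/2$. An $(i+1)$-blocked edge is
long or has two $i$-blocked child edges, so $N_{i+1}\le N+N_i/2$. Therefore
$N_i\le2N+2^{1-i}\Delta$ for $i\ge2$.

If $v$ is $jb$-deep, then a child edge of $v$ is $(j-1)$-blocked, or its parent
edge is long, or the sibling of its parent edge is $(j-1)$-blocked. There are at
most $2N_{j-1}+N$ such vertices.
\end{proof}

\section{Discretized branch lengths}\label{sec:grid}

We now prove Theorem~\ref{thm:main}, using the lemmas in the appendix.

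\subsection{Upper bound}

Take $\eps=1/(2\Upsilon)$, so that lengths within $\eps$ of each other are equal.
Let $T\in\Y_{f,G}\grid$ have the wrong topology. By
Propositions~\ref{prop:power}, \ref{prop:select} and~\ref{prop:disc}(a), there
are $N\ge c\Delta$ disjoint pairs of clades of $T^0$ with
\begin{equation}\label{eq:B}
B(T^0,T)\ge c\sum_{i=1}^Nm(x_i)m(y_i).
\end{equation}
Each length has boundedly many possible values. So by
Proposition~\ref{prop:backbone}, at most $\Delta^{C\Delta}$ trees have a given set
of $\Delta$ dirty tips. By~\eqref{eq:markov}, ML fails with probability at most
$\sum_Te^{-kB(T^0,T)}$.

\paragraph{Solvable and critical cases}
Let $m_*$ be the least signal of a clade of $T^0$. There are fewer than $4n$
clades, so the failure probability is at most
\[
\sum_{\Delta\ge4}n^{C\Delta}e^{-ckm_*^2\Delta}.
\]
This is at most $\delta$ if $k\ge\kappa m_*^{-2}\log n$ with $\kappa$ large. If
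$g$ is solvable, then $m_*\ge\lim_hm_h>0$ by Lemma~\ref{lem:mono}(a). If $g=g^*$
is not solvable, Lemmas~\ref{lem:mono}(b) and~\ref{lem:decay} give
$m_*\ge c/\log n$ for $r\le3$ and $m_*\ge c/\sqrt{\log n}$ for $r=4$. This proves
the first three upper bounds.

\paragraph{Polynomial case}
Let $\gamma=g/g^*-1>0$ and $k\ge\kappa n^{2\gamma}$, and put $a(x)=n^\gamma m(x)$.
By Lemma~\ref{lem:weak}, at most $Ct^{1/\gamma}$ clades have $a(x)\le t$. So the
$j$th smallest value of $a$ is at least $cj^\gamma$, and~\eqref{eq:B} gives
\begin{equation}\label{eq:B1}
kB(T^0,T)\ge c\kappa\Delta^{1+\gamma}.
\end{equation}
Let $A=\lceil\max\{a(x):x\in S_{R_\Delta}\}\rceil$, with $R_\Delta$ from
Proposition~\ref{prop:disc}(b). A single discordant pair is a battery, so
Proposition~\ref{prop:power} also gives
\begin{equation}\label{eq:B2}
kB(T^0,T)\ge c\kappa\Delta^{-C}A .
\end{equation}
Take the geometric mean of~\eqref{eq:B1} and~\eqref{eq:B2} with weights
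$1-\alpha$ and $\alpha$. For a small constant $\alpha>0$ this yields
$kB(T^0,T)\ge c\kappa\Delta(A\Delta)^\alpha$.

Every dirty tip is within distance $C\log\Delta$ of the root of a clade with
$a\le A$. So the dirty tips lie in a set of at most $CA^{1/\gamma}\Delta^C$ clades
that depends only on $T^0$, $A$ and $\Delta$. At most $(A\Delta)^{C\Delta}$ trees
therefore have given values of $A$ and $\Delta$. The failure probability is at
most
\[
\sum_{\Delta\ge4}\sum_{A\ge1}
\exp\big(C\Delta\log(A\Delta)-c\kappa\Delta(A\Delta)^\alpha\big),
\]
which tends to $0$ as $\kappa\to\infty$. This proves the fourth upper bound.

\subsection{Lower bound}

\begin{proposition}[Lower bound for all methods]\label{prop:lower}
Let $h\ge0$ and $n'=\lfloor n/2^h\rfloor\ge5$. On the class of phylogenies with
all lengths equal to $g$, every estimator has
$k_0(\Psi,n)\ge c\,m_h^{-2}\log(n'-3)$.
\end{proposition}

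\begin{proof}
Take any binary tree with $n'$ leaves and replace each leaf by a complete binary
tree of height $h$. Split leaves until there are $n$ of them, and give every edge
length $g$. Call the result $T^0$. Each of the $n'-3$ internal edges of the
initial tree is surrounded by four clades, whose signals are at most $m_h$ by
Lemma~\ref{lem:mono}(a). Pairing these clades in the two other ways gives
$J=2(n'-3)$ trees $T^1,\dots,T^J$ in all, with distinct topologies.

Fix $j$, and let $Z_1,\dots,Z_4$ be the centered posteriors of the four clades
involved. Consider the densities of $\mu_{T^0}$ and $\mu_{T^j}$ with respect to
independent sampling of these clades. Each is an average of
$\prod_i(1+e^{-g}Z_i(s_i))$ in which every $s_i$ is uniform. So each is at least
$(1-e^{-g})^4$ and equals $1+O(\sum_{i<i'}\|Z_i\|\|Z_{i'}\|)$. Hence
$\chi^2(\mu_{T^j}\,\|\,\mu_{T^0})\le Cm_h^2$.

Suppose that $\Psi$ has error at most $\delta$ with $k$ sites, and let $E_j$ be
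the event that it returns the topology of $T^j$. By Cauchy--Schwarz,
\[
\tfrac14\le\P_{T^j}[E_j]^2\le(1+Cm_h^2)^k\,\P_{T^0}[E_j].
\]
Since $\sum_j\P_{T^0}[E_j]\le1/2$, summing gives $n'-3\le e^{Ckm_h^2}$.
\end{proof}

Take $h=0$ in the solvable case, $h=\lfloor\frac12\log_2n\rfloor$ in the critical
cases, and $h=\lfloor\log_2(n/5)\rfloor$ in the polynomial case. By
Lemma~\ref{lem:decay} the resulting bounds match the upper bounds. This completes
the proof of Theorem~\ref{thm:main}.

\section{Real branch lengths}\label{sec:real}

Throughout this section $T^0\in\Y_{f,g}$ and $g\le g_0(r)$, where $g_0(r)\le1/4$
is sufficiently small. Set $\lambda=1/200$.

\subsection{Messages and influences}

Let $\W_0=\prod_e[w_e^0/2,2w_e^0]$. For $w\in\W_0$, let $\mu_w$ and $Z_x(w)$ be
computed on the topology of $T^0$ with lengths $w$. The data still come from
$T^0$. The \emph{message} of a clade $x$ along its stem $e$ is
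$M_x=1+\theta_eZ_x$. It is proportional to the likelihood of the leaf states of
$x$, as a function of the state at the far end of $e$. Its entries lie in
$[c,r]$. If $x$ has child clades $y,z$, then $M_x\propto P_e(M_yM_z)$. The
\emph{score} of an edge $e$ with clades $x,x'$ is
\[
\zeta_e(w)=\frac{\partial\log\mu_w}{\partial w_e}
=-\frac{\theta_e\ip{Z_x}{Z_{x'}}}{1+\theta_e\ip{Z_x}{Z_{x'}}}.
\]
It is a bounded Lipschitz function of $w_e,Z_x,Z_{x'}$. The Fisher information is
$I_{ee'}=\E[\zeta_e(w^0)\zeta_{e'}(w^0)]$.

Let $e=e_0,e_1,\dots,e_\ell=e'$ be the path between two distinct edges, and write
$\ell=\ell(e,e')$. Let $v_j$ be the vertex between $e_{j-1}$ and $e_j$, and let
$M_j$ be the \emph{side message} arriving at $v_j$ along its third edge. For a
\emph{trajectory} $s\in\mathbb Z_r^\ell$ and vectors $a,b$, put
\[
W(s)=\frac1r\prod_{j=1}^\ell M_j(s_j)\prod_{j=1}^{\ell-1}P_{e_j}(s_j,s_{j+1}),
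\qquad\Phi(a,b)=\sum_sa(s_1)W(s)b(s_\ell).
\]
Write $s\perp s'$ if $s_j\ne s_j'$ for all $j$. Exchanging two trajectories after
their first meeting, as in Karlin and McGregor~\cite{KM59}, gives
\begin{multline}\label{eq:km}
\Phi(a,b)\Phi(a',b')-\Phi(a',b)\Phi(a,b')\\
=\sum_{s\perp s'}W(s)W(s')\,a(s_1)a'(s_1')
\big[b(s_\ell)b'(s_\ell')-b'(s_\ell)b(s_\ell')\big].
\end{multline}

\begin{definition}[Influence]
The \emph{influence} $\Lambda(e,e')\in[0,1]$ is the supremum of
\[
\Phi(1,1)^{-2}\sum_{s\perp s'}W(s)W(s')
\]
over $w\in\W_0$ and over all replacements of at most two side messages by nonzero
nonnegative vectors. We set $\ell(e,e)=0$ and $\Lambda(e,e)=1$.
\end{definition}

The influence is a function of one site. If the message $a$ enters the path along
$e$, the posterior passed on to $e'$ is the functional
$b\mapsto\Phi(a,b)/\Phi(a,1)$. Apply~\eqref{eq:km} with $b'=1$ and with $a'-a$ in
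place of $a'$. Since messages are bounded below, we obtain the following.
\begin{itemize}
\item[(S)] If the message entering along $e$ changes from $a$ to $a'$, then the
posterior passed to $e'$, the message sent along $e'$ and the score of $e'$ change
by at most $C\Lambda(e,e')\|a-a'\|$. Their derivatives in $w_e$ are thus at most
$C\Lambda(e,e')$. This remains true when two side messages are arbitrary.
\end{itemize}

\subsection{Main steps of the proof}

We deduce Theorem~\ref{thm:real} from three estimates, which are proved in the
next two subsections.

\begin{proposition}[Decay of influence]\label{prop:infl}
For all edges, $\E\Lambda(e,e')\le C\lambda^{\ell(e,e')}$.
\end{proposition}

\begin{proposition}[Diagonal dominance]\label{prop:fisher}
For all edges, $1\le I_{ee}\le C$ and
$|I_{ee'}|\le\lambda^{\ell(e,e')}\sqrt{I_{ee}I_{e'e'}}$.
\end{proposition}

\begin{proposition}[Separation without a grid]\label{prop:sep}
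For each $0<\eps\le f/2$ there is $c_1>0$ such that $B(T^0,T)\ge c_1\Delta(T)$ for
every phylogeny $T$ with the wrong topology.
\end{proposition}

Let $\W=\{w:\max_e|w_e-w_e^0|\le\eps\}\subseteq\W_0$. We first choose $\eps$.

\begin{claim}[Expected scores]\label{cl:score}
If $\eps$ is a small enough constant, there are numbers $\alpha_{ee'}\ge0$ with
$\sum_{e'}8^{\ell(e,e')}\alpha_{ee'}\le1/2$ such that, for all $w=w^0+u\in\W$,
\[
|\E\zeta_e(w)+I_{ee}u_e|\le\sum_{e'}\alpha_{ee'}\sqrt{I_{ee}I_{e'e'}}\,|u_{e'}| .
\]
\end{claim}

\begin{proof}
We have $\E\zeta_e(w^0)=0$ and $\E\,\partial_{e'}\zeta_e(w^0)=-I_{ee'}$. Let
$\ell=\ell(e,e')$. The derivative $\partial_{e'}\zeta_e$ is a $C(\ell)$-Lipschitz
function of the lengths on the path and the posteriors of the $\ell+2$ clades
attached to it. By (S) and Proposition~\ref{prop:infl}, each of these posteriors
moves by $O(\eps)$ in mean between $w^0$ and $w$. The same two facts bound
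$\E|\partial_{e'}\zeta_e|$ by $C\lambda^\ell$. Hence
\[
|\E\,\partial_{e'}\zeta_e(w)+I_{ee'}|\le\min\{C\lambda^\ell,C(\ell)\eps\},
\]
with constants independent of $\eps$. Integrate from $w^0$ to $w$. By
Proposition~\ref{prop:fisher} we may take
$\alpha_{ee'}=\lambda^\ell\mathbf 1_{\{\ell\ge1\}}+\min\{C\lambda^\ell,C(\ell)\eps\}$.
At most $2^{\ell+1}$ edges are at distance $\ell$ from $e$, and
$\sum_{\ell\ge1}2^{\ell+1}(8\lambda)^\ell<1/4$. The contribution of the second
term tends to $0$ with $\eps$ by dominated convergence.
\end{proof}

Fix such an $\eps$. Let $H$ be a large integer, to be chosen at the end, and put
$\eta=8^{-H}$. The constants $c,C$ below do not depend on $H$. Write $\hat\E$ for
the average over the $k$ sites.

\begin{claim}[Concentration]\label{cl:conc}
If $k\ge\kappa\log n$ with $\kappa=\kappa(H)$ large, then with probability at
least $1-\delta/2$ the following hold for all $e,e'$:
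\begin{gather}
\hat\E\Lambda(e,e')\le C\lambda^{\ell(e,e')}+\eta,\qquad
\hat\E\min\Big\{1,\eta\sum_{e''}\Lambda(e,e'')\Big\}\le C\eta,\label{eq:E1}\\
\sup_{w\in\W}|\hat\E\zeta_e(w)-\E\zeta_e(w)|\le C\eta.\label{eq:E2}
\end{gather}
\end{claim}

\begin{proof}
The bounds~\eqref{eq:E1} follow from Proposition~\ref{prop:infl}, Hoeffding's
inequality and a union bound. For~\eqref{eq:E2}, fix $e$. Consider the vectors in
$\W$ that equal $w^0$ on edges with $\ell(e,e')>H$ and lie on a grid of mesh
$2^{-H}\eta$ on the other edges. There are at most $C(H)$ of them. By (S), every
$w\in\W$ has such a $w'$ with
\[
|\zeta_e(w)-\zeta_e(w')|\le C\eta+C\min\Big\{1,\sum_{\ell(e,e')>H}\Lambda(e,e')\Big\}.
\]
The right side is bounded, does not depend on $w$, and has mean $O(\eta)$. Apply
Hoeffding's inequality to it and to each $\zeta_e(w')$.
\end{proof}

Assume~\eqref{eq:E1} and~\eqref{eq:E2}, and let $\hat T$ be a maximizer of $\LL$
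with the wrong topology and lengths $\hat w$. The definitions of $\Delta$ and $F$,
and Proposition~\ref{prop:backbone}, apply unchanged to lengths in $[0,\infty]$.
A \emph{boundary edge} of a component of $F$ is an edge of that component
incident with a terminal. Each component has at most four. For $e\in F$, let
$D_e$ be the least value of $\ell(e,e')$ over the boundary edges $e'$ of its
component.

\begin{claim}[Fitted lengths in the backbone]\label{cl:max}
For $e\in F$ we have $|\hat w_e-w_e^0|\le C(8^{-D_e}+\eta)$.
\end{claim}

\begin{proof}
Fix a component $K$, and let $w=w^0+u\in\W$ equal $\hat w$ on $K$ and $w^0$
elsewhere. Put $\omega_e=8^{-D_e}+\eta$. For $e\in K$, the score of $e$ in $\hat T$
and the score $\zeta_e(w)$ are computed by the same recursion on $K$. Only the
messages entering at the terminals differ. Changing these one at a time, (S)
bounds the difference of the scores by $C\sum_{e'}\Lambda(e',e)$, where $e'$ runs
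over the boundary edges. So by~\eqref{eq:E1} and~\eqref{eq:E2},
\[
\frac1k\,\frac{\partial\LL}{\partial w_e}(\hat T)=\E\zeta_e(w)+O(\omega_e).
\]
Moving $\hat w_e$ toward $w_e^0$ stays in the search space, so $u_e$ times the left
side is nonnegative. With $y_e=\sqrt{I_{ee}}\,|u_e|$, Claim~\ref{cl:score} gives
\[
y_e\le\sum_{e'\in K}\alpha_{ee'}y_{e'}+C\omega_e .
\]
Since $\omega_{e'}\le8^{\ell(e,e')}\omega_e$, the maximum $Y$ of $y_e/\omega_e$ over
$K$ satisfies $Y\le Y/2+C$.
\end{proof}

Call $e\in F$ \emph{far} if $D_e>H$. At most $C2^H\Delta$ edges of either tree are
not far. Let $\tilde T$ be obtained from $\hat T$ by giving each far edge its true
length.

\begin{claim}[Resetting the far edges]\label{cl:reset}
We have $\LL(\tilde T)\ge\LL(T^0)-C4^{-H}k\Delta$.
\end{claim}

\begin{proof}
Let $T'$ be obtained from $T^0$ by giving each far edge its fitted length. The far
edges form at most $C2^H\Delta$ connected components $K$. Each has at most two
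terminals, because the other edges of its backbone component form at most two
connected sets.

Fix a site. Given states $\tau$ at the terminals of $K$, let $\psi_K(w;\tau)$ be
the sum of $\prod_{uv\in K}P_{uv}(\sigma_u,\sigma_v)$ over the states of the other
internal vertices of $K$. In each of $\hat T,\tilde T,T',T^0$, the probability of
the site is a sum over terminal states of $\prod_K\psi_K$ times a nonnegative
factor that involves no far edge.

As a function of the state at one terminal, with the other terminal fixed,
$\psi_K$ is proportional to the product of the messages arriving there along edges
$e$ of $K$. By Claim~\ref{cl:max}, $|\hat w-w^0|\le C\eta$ on $K$. So by (S), the
logarithm of each such message changes by at most
$C\min\{1,\eta\sum_{e'}\Lambda(e,e')\}$ between $w^0$ and $\hat w$. Let $E_K$ be the
sum of these bounds over the at most four edges of $K$ at its terminals. Then
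there is a number $h_K$, independent of $\tau$, with
\[
|\log\psi_K(\hat w;\tau)-\log\psi_K(w^0;\tau)-h_K|\le2E_K\qquad\text{for all }\tau.
\]
Both $\log(\mu_{\hat T}/\mu_{\tilde T})$ and $\log(\mu_{T'}/\mu_{T^0})$ are
therefore within $2\sum_KE_K$ of $\sum_Kh_K$. Summing over the sites and
using~\eqref{eq:E1},
\[
\LL(\tilde T)-\LL(T^0)\ge\LL(\hat T)-\LL(T')-C2^H\eta k\Delta .
\]
Finally, $\LL(\hat T)\ge\LL(T')$ because $\hat T$ is a maximizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Take $H$ so large that $\eta<f/2$. Move each length of $\tilde T$ to the nearest
point of $[\eta,1/\eta]$. This affects only edges outside $F$, and it lowers the
logarithm of each of their transition probabilities by at most $C\eta$.

The resulting tree has the same tips and broken pairs as $\hat T$. Indeed, a
truncated length is not within $\eps$ of $[f,g]$, either before or after the
change. Resetting far edges only improves the agreement of corresponding edges of
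$F$. It cannot repair a broken pair, because a path of at most three edges between
dirty tips has no edge in $F$. In particular all cherries remain broken, so no
larger clade becomes shared.

So the resulting tree belongs to the deterministic family $\mathcal T_\Delta$ of
trees with the wrong topology, $\Delta$ dirty tips, lengths in $[\eta,1/\eta]$, and
true lengths on the far edges. Partition $\mathcal T_\Delta$ according to the dirty
tips, the completion of $F$, and the lengths of the edges that are not far,
rounded to multiples of $\eta^2$. By Proposition~\ref{prop:backbone} there are at
most $n^{C(H)\Delta}$ classes. Fix one representative of each.

On $[\eta,1/\eta]$ the logarithms of the transition probabilities are
$C/\eta$-Lipschitz. So $\LL$ varies by at most $C2^H\eta k\Delta$ within a class.
By Claim~\ref{cl:reset}, some representative $T$ has
$\LL(T)\ge\LL(T^0)-C4^{-H}k\Delta$. Choose $H$ with $C4^{-H}\le c_1$.
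By~\eqref{eq:markov} and Proposition~\ref{prop:sep}, such a representative exists
with probability at most
\[
\sum_{\Delta\ge4}n^{C(H)\Delta}e^{-c_1k\Delta/2}.
\]
This is at most $\delta/2$ for large $\kappa$. Together with Claim~\ref{cl:conc},
it proves the theorem.
\end{proof}

\subsection{Proofs of Propositions~\ref{prop:infl} and~\ref{prop:sep}}

For a clade $x$ whose stem leads to the vertex $v$, define
\[
\Gamma_x=\sup_{w\in\W_0}\max_{s\ne\sigma_v}\sqrt{M_x(s)/M_x(\sigma_v)} .
\]
This is a function of the increments in $x$ and on its stem.

\begin{claim}[Accuracy of messages]\label{cl:gamma}
We have $\E\Gamma_x\le C_r\sqrt g$.
\end{claim}

\begin{proof}
Let $e$ be the stem and $y,z$ the child clades. For a leaf, read
$\Gamma_y\Gamma_z=0$. Throughout $\W_0$ we have $\theta_e\ge1/2$, and $p_e$ is
within a factor $C_r$ of $w_e^0$. If the increment on $e$ is zero, the recursion
for messages gives $\Gamma_x^2\le C_r(\Gamma_y^2\Gamma_z^2+w_e^0)$. The increment
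is nonzero with probability at most $w_e^0$, and in any case
$\Gamma_x^2\le C_r/w_e^0$. Since $\Gamma_y$ and $\Gamma_z$ are independent,
\[
\E\Gamma_x\le C_r(\E\Gamma_y\,\E\Gamma_z+\sqrt g).
\]
For small $g$ the claim follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:infl}]
The ratio defining $\Lambda$ is the probability that two independent trajectories
with law proportional to $W$ never meet. We may assume $\ell\ge3$. Fix three
disjoint intervals of $\lfloor\ell/3\rfloor$ indices. One of them, say $J$,
contains no replaced message. Let $W_J$ be the product of the factors of $W$ that
involve only indices in $J$, and let $\sigma$ be the trajectory of true states.

Transition probabilities are at least $c$. So, whatever a trajectory does outside
$J$, it equals $s$ on $J$ with conditional probability at most
$\min\{1,CW_J(s)/W_J(\sigma)\}$. Two trajectories therefore fail to meet on $J$
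with probability at most
\[
C\sum_{s\perp s'\text{ on }J}\left(\frac{W_J(s)W_J(s')}{W_J(\sigma)^2}\right)^{1/4}.
\]
At each vertex at least one of $s,s'$ differs from $\sigma$. So the side message
there contributes at most $\Gamma^{1/2}+\Gamma$, whose mean is at most
$C_rg^{1/4}$. Each edge contributes at most
$\sup_wP_{e_j}(\sigma_j,\sigma_{j+1})^{-1/2}$, whose mean is at most $C_r$. These
bounds depend on disjoint sets of increments, so they are independent. Summing
over $s,s'$ and the three intervals gives
$\E\Lambda\le C(C_rg^{1/4})^{\lfloor\ell/3\rfloor}\le C\lambda^\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Shared clades need not be identical, so we first replace them by estimates of
their root states. Let the tip $x$ have child clades $x_1,x_2$. Let
$\hat\sigma_{x_j}$ maximize $M_{x_j}(w^0)$, with ties broken uniformly. By
Claim~\ref{cl:gamma} it differs from $\sigma_x$ with probability at most
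$C_r\sqrt g$ under $T^0$. The same holds under $T$, since the lengths $w$ of $T$ in
this clade satisfy $w\le2g$ and $w/2\le w^0\le2w$. If $x$ is a leaf, put
$x_1=x_2=x$ and keep its state.

By symmetry and the Markov property, these variables follow the substitution
model under both trees. The two underlying phylogenies are the reduced trees with
two pendant edges attached to each tip that is not a leaf. Each new edge is at
least as long as the corresponding stem and has length at most $\log2$. Let
$\mathrm D^0,\mathrm D$ be the two metrics. Let $S'$ be the set $S_{R+2}$ for these
two phylogenies, with their leaves as tips and with $\eps/2$ in place of $\eps$.
Here $R$ is as in Proposition~\ref{prop:disc}(a).

Let $\{x,y\}$ be $R$-discordant. We have
\[
\dd(x,y)=\tfrac14\sum_{i,j}\mathrm D(x_i,y_j)-\tfrac12\mathrm D(x_1,x_2)-\tfrac12\mathrm D(y_1,y_2),
\]
and likewise for $\dd^0$. So one of $x_1,x_2,y_1,y_2$ lies in $S'$. If
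$\dd^0(x,y)>R+4$, then the pair $\{x_1,y_1\}$ shows that $x_1\in S'$. In either
case $x$ is within $\mathrm D^0$-distance $R+5$ of $S'$. Hence
$|S'|\ge c|S_R|\ge c\Delta$. Now apply Propositions~\ref{prop:power}
and~\ref{prop:select} to the two new phylogenies, where every tip has signal $1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fisher}}

All messages are now computed at $w^0$. The off-diagonal estimates must be uniform
in $f$, since $g_0$ may not depend on $f$.

\begin{claim}[A weighted affinity bound]\label{cl:beta}
There is $\beta\le C_r\sqrt g$ such that, for every message $M$, every nonzero
nonnegative vector $\varphi$ and all states $s\ne s'$,
\[
\E\frac{M(s)^{3/2}M(s')^{1/2}}{\ip\varphi M}\le\beta\,\E\frac{M(s)^2}{\ip\varphi M}.
\]
In particular, taking $\varphi=\mathbf 1_{\{s\}}$, we get $\E\sqrt{M(s)M(s')}\le\beta$.
\end{claim}

\begin{proof}
We use induction on the clade. Let $e$ be its stem and $y,z$ its child clades. Both
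integrands are homogeneous of degree one. So we may take $M=P_eN$ with
$N=M_yM_z$, where $M_y$ and $M_z$ are independent. Applying the hypothesis to one
factor at a time shows that $N$ satisfies the inequality with constant $\beta^2$.
For a leaf with state $\sigma$ we take $N=r\mathbf 1_{\{\sigma\}}$, which satisfies
it with constant $0$ for positive $\varphi$.

We have $\ip\varphi M=\ip{P_e\varphi}N$, and the entries of $P_e\varphi$ are within
a factor $1/p_e$ of each other. Put $A_t=\E[N(t)^2/\ip{P_e\varphi}N]$. The law of
$N$ is invariant under permutations, so $A_t\le A_s/p_e$. Moreover
\[
M(s)^{3/2}M(s')^{1/2}\le C_r\Big(\sum_{t\ne s}N(s)^{3/2}N(t)^{1/2}
+p_e^{1/2}N(s)^2+p_e^{3/2}\sum_tN(t)^2\Big).
\]
So the left side of the claim is at most $C_r(\beta^2+\sqrt g)A_s$. Since
$M(s)\ge N(s)/2$, the expectation on the right is at least $A_s/4$. For small $g$
the induction closes with $\beta$ a suitable multiple of $\sqrt g$.
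\end{proof}

Fix $e\ne e'$, and let $a,b$ be the messages entering the path along $e$ and $e'$.
Let $\E_Q$ denote expectation when the $\ell+2$ clades attached to the path are
independent. The true law has density $\Phi=\Phi(a,b)$ with respect to this one,
and $\partial\Phi/\partial w_e=\Phi(1,b)-\Phi$. Hence $I_{ee}=J-1$ and
$I_{e'e'}=J'-1$, where
\[
J=\E_Q\frac{\Phi(1,b)^2}\Phi,\qquad J'=\E_Q\frac{\Phi(a,1)^2}\Phi,
\qquad\text{and}\qquad
I_{ee'}=\E_Q\Big[\frac{\Phi(1,b)\Phi(a,1)}\Phi-\Phi(1,1)\Big].
\]

\paragraph{Diagonal entries}
The upper bound holds because scores are bounded. The density $\Phi(1,b)$ makes
the two clades of $e$ independent. Their messages then have different maximizers,
with uniform tie-breaking, with probability at least $1/2$. Under the true law
this event has probability at most $C_r\sqrt g$, by Claim~\ref{cl:gamma}. By
Cauchy--Schwarz, $J\ge1/(4C_r\sqrt g)\ge2$. So $I_{ee}\ge1$ and $J\le2I_{ee}$.

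\paragraph{Off-diagonal entries}
Write $\lesssim$ for inequality up to a factor $C_r^\ell$. By~\eqref{eq:km},
$|I_{ee'}|\le\sum_{s\perp s'}(X_1+X_2)$, where
\[
X_1=\E_Q\frac{a(s_1)W(s)\,W(s')b(s_\ell')}\Phi,\qquad
X_2=\E_Q[W(s')\pi],\qquad\pi=\frac{a(s_1)W(s)b(s_\ell)}\Phi\le1 .
\]
It suffices to show that $X_1,X_2\lesssim\beta^{\ell/3}\sqrt{JJ'}$, since $\beta$
tends to $0$ with $g$.

For $X_1$, put $Y=\prod_j(M_j(s_j')/M_j(s_j))^{1/4}$. By Cauchy--Schwarz,
\[
X_1^2\le\E_Q\frac{(a(s_1)W(s)Y)^2}\Phi\;\E_Q\frac{(W(s')b(s_\ell')/Y)^2}\Phi .
\]
The density $\Phi$ is linear in each side message. Applying Claim~\ref{cl:beta} to
them one at a time removes $Y$ and gains $\beta^\ell$ in each factor. So
$X_1^2\le\beta^{2\ell}J'J$.

For $X_2$, condition on each of $a$ and $b$ up to a permutation of its entries. By
Cauchy--Schwarz it is enough to prove the bound for the conditional versions of
$X_2,J,J'$. These satisfy $X_2\le1\le\min\{J,J'\}$. Put $q_0=\min a$,
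$q_\ell=\min b$, and $q_j=p_{e_j}$ for $0<j<\ell$. For $0\le i<j\le\ell$, bound
$\Phi$ from below by the trajectory that follows $s'$ on $(i,j]$ and $s$ elsewhere.
This gives
\[
\pi\le\frac{C_r\,W_{(i,j]}(s)}{q_iq_j\,W_{(i,j]}(s')},
\]
where $W_{(i,j]}$ collects the factors of $W$ within that interval. By
Claim~\ref{cl:beta},
\begin{equation}\label{eq:X2}
X_2\le\E_Q[W(s')\sqrt\pi]\lesssim\beta^{j-i}/\sqrt{q_iq_j}.
\end{equation}

Next we bound $J$ from below. Fix a state $t$ and put $V=\prod_jM_j(t)$, so that
$\E_QV=1$. With probability at least $r^{-2}$ we have $a(t)=q_0$ and $b(t)\ge1$.
Fix any such $a,b$. Then $\Phi(1,b)\gtrsim V$, and Jensen's inequality gives
$\E_Q[V^2/\Phi]\ge(\E_Q\sqrt{V\Phi})^{-2}$. Sort the trajectories in $\Phi$ by the
number $i$ of steps before their first visit to $t$. Each of these steps
contributes a factor $\beta$, so
\[
\E_Q\sqrt{V\Phi}\lesssim\max\Big\{\beta^\ell,\ \max_{0\le i<\ell}\beta^i\sqrt{q_i}\Big\}.
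\]
Hence either $\sqrt J\gtrsim\beta^{-\ell/3}$, or $\sqrt J\gtrsim q_i^{-1/2}$ for
some $i\le\ell/3$. Symmetrically, either $\sqrt{J'}\gtrsim\beta^{-\ell/3}$, or
$\sqrt{J'}\gtrsim q_j^{-1/2}$ for some $j\ge2\ell/3$. If one of the first
alternatives holds, use $X_2\le1$. Otherwise use~\eqref{eq:X2}. In both cases
$X_2\lesssim\beta^{\ell/3}\sqrt{JJ'}$, which proves
Proposition~\ref{prop:fisher}.\qed

\appendix
\section{Lemmas on root reconstruction}

\subsection{Comparison with complete trees}

\begin{lemma}[Comparison of signals]\label{lem:mono}
Let $x$ be a rooted binary tree with lengths at most $g$.
\begin{enumerate}
\item[(a)] If $x$ has height at most $h$, then $m(x)\ge m_h$. If all lengths equal
$g$ and every leaf is at least $h$ edges from the root, then $m(x)\le m_h$.
\item[(b)] If $x$ has at most $n$ leaves, then $m(x)\ge m_{\lceil C\log n\rceil}-1/n$.
\end{enumerate}
\end{lemma}

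\begin{proof}
By Jensen's inequality, processing the leaf states cannot increase the signal. We
can lengthen an edge by adding one independent increment to all leaves below it.
We can also extend a leaf to a subtree by running the model. This proves (a), and
reduces (b) to the case where all lengths are $g$.

Reveal the states of the at most $n$ internal vertices at level $h$. By (a), the
signal becomes at least $m_h$. The positive matrix $P_e$ contracts Hilbert's
projective metric by a factor $\tau=\tau(r,g)<1$~\cite{Bir57}, and multiplication
by a positive vector preserves that metric. So changing one revealed state moves
the root posterior by at most $C\tau^h$. The posterior given the leaves alone is an
average over the revealed states. Hence $m(x)\ge m_h-Cn\tau^h$.
\end{proof}

\subsection{Counting weak clades}

The proof uses the standard linear estimators of the root state; see~\cite{EKPS00}.

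\begin{lemma}[Few weak clades]\label{lem:weak}
Let $\gamma=g/g^*-1>0$. A phylogeny with $n$ leaves and lengths at most $g$ has at
most $Cnt^{1/\gamma}$ clades of signal at most $t$.
\end{lemma}

\begin{proof}
Fix $\xi$ with $\ip\xi1=0$ and $\|\xi\|=1$. Let $x$ have child clades $y,z$, and
write $\theta_y$ for the parameter of the stem of $y$. The variable
$Y_y=\ip\xi{Z_y}/(\theta_ym(y))$ has conditional mean $\xi(\sigma_x)$ given
$\sigma_x$. Its second moment is at most $2^{1+\gamma}/m(y)$, because
$e^{2g}=2^{1+\gamma}$. Also $\E[Y_yY_z]=1$. Let $Y$ be the average of $Y_y$ and
$Y_z$ with weights proportional to $m(y)$ and $m(z)$. Then
$1=\E[Y\ip\xi{Z_x}]\le\sqrt{m(x)\E Y^2}$, so
\[
\frac1{m(x)}\le\E Y^2\le\frac12+\frac{2^{1+\gamma}}{m(y)+m(z)} .
\]
Put $u=m/(1+c_0m)$ with $c_0=1/(2^{1+\gamma}-2)$. This is a concave function of
$m$, and the last display gives $u(x)\ge2^{-\gamma}(u(y)+u(z))/2$. Therefore
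$s_x=u(x)^{-1/\gamma}$ satisfies
\[
s_x\le s_y+s_z\qquad\text{and}\qquad s_x\le K\min\{s_y,s_z\},\quad K=2^{1+1/\gamma}.
\]
Fix $s>0$ and a leaf $o$. Sum the nonnegative quantities
$(s_y\wedge s)+(s_z\wedge s)-(s_x\wedge s)$ over the non-leaf clades $x$ that avoid
$o$. The sum telescopes and is at most $Cn$. Each $x$ with $s_x\ge Ks$ contributes
$s$, so there are at most $Cn/s$ of these. The same bound holds for leaves, where
$s_x$ is a constant. Each non-leaf clade containing $o$ has a child clade avoiding
$o$, and these children are distinct. So at most $Cn/s$ clades in all have
$s_x\ge K^2s$. Finally, $m(x)\le t$ implies $s_x\ge t^{-1/\gamma}$.
\end{proof}

\subsection{Decay of the signal}

The expansion to second order below is due to Sly~\cite{Sly11}. For third-order
expansions with four states see~\cite{MSS23}. We derive what we need for the
binary tree.

\begin{lemma}[Rates of decay]\label{lem:decay}
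Suppose that $m_h\to0$. If $g>g^*$, then $m_h\asymp2^{-\gamma h}$. If $g=g^*$, then
$m_h\asymp h^{-1}$ for $r\le3$ and $m_h\asymp h^{-1/2}$ for $r=4$.
\end{lemma}

\begin{proof}
Let $\theta=e^{-g}$, and let $X,Y$ be independent copies of $\theta Z$ at height
$h$. Put $a=a_h=\theta^2m_h$, $U=\ip XY$ and $V=XY-U$, where the product is
pointwise. By Bayes' rule, the centered posterior $Z'$ at height $h+1$ satisfies
\begin{equation}\label{eq:rec}
\E\,\phi(Z')=\E\Big[(1+U)\,\phi\Big(\frac{X+Y+V}{1+U}\Big)\Big]
\end{equation}
for every $\phi$. Here $X,Y$ are bounded and $1+U\ge1-\theta^2$. In particular
\begin{equation}\label{eq:m}
(r-1)m_{h+1}=\E\frac{\|X+Y+V\|^2}{1+U}.
\end{equation}
Write $(1+U)^{-1}=1-U+U^2/(1+U)$. Monomials of degree one in $X$ or in $Y$ have
mean zero. Those of degree at least two in both have mean $O(a^2)$. So
$m_{h+1}=2\theta^2m_h+O(m_h^2)$. If $g>g^*$, then $2\theta^2=2^{-\gamma}<1$. Thus
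$m_h$ decays geometrically, the relative errors are summable, and
$m_h\asymp2^{-\gamma h}$.

Now let $\theta^2=1/2$, so that $a_{h+1}/a_h\to1$. We use the following elementary
fact. If $b_{h+1}=\beta b_h+(c+o(1))a_h^p$ with $0\le\beta<1$, then
$b_h/a_h^p\to c/(1-\beta)$, and the corresponding statement holds for upper
bounds. Let $b_h^{(p)}=\E\|X\|^p$. The argument of $\phi$ in~\eqref{eq:rec} has norm
at most $\|X\|+\|Y\|+C\|X\|\|Y\|$. So for integers $p\ge3$,
\[
b_{h+1}^{(p)}\le2\theta^pb_h^{(p)}+C(p)\sum_{i=1}^{p-1}b_h^{(i)}b_h^{(p-i)} .
\]
Since $2\theta^p<1$, induction on $p$ gives $b_h^{(p)}=O(a^{p/2})$. A Taylor
remainder of degree $p$ in~\eqref{eq:rec} therefore contributes $O(a^{p/2})$.

We have $\E U^2=(r-1)a^2$ and $\E\|XY\|^2=(r-1)^2a^2$. The terms of degree four
in~\eqref{eq:m} have mean $\E[\|V\|^2-2U^2]=(r-1)(r-4)a^2$. Hence
\[
m_{h+1}=m_h+\tfrac{r-4}4m_h^2+O(m_h^{5/2}),
\]
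and $m_h\asymp1/h$ for $r\le3$.

For $r=4$, relabel the states by $\mathbb Z_2^2$ and use its three nontrivial
characters as an orthonormal basis. Then $V_1=X_2Y_3+X_3Y_2$, and cyclically. The
law of $X$ is invariant under permuting the coordinates and under changing the
signs of two of them. So the only nonzero third moment is $t_h=\E X_1X_2X_3$. Put
$q_h=\E\|X\|^4$. From~\eqref{eq:rec},
\[
t_{h+1}=\theta^3\big(2t_h+6a^2+O(a^{5/2})\big),\qquad
q_{h+1}=\theta^4\big(2q_h+30a^2+O(a^{5/2})\big).
\]
Thus $t_h\sim3(1+\sqrt2)a^2$ and $q_h\sim15a^2$. In~\eqref{eq:m}, the terms of
degree five and six have means
\[
-2\,\E[U\ip{X+Y}V]=-24at_h,\qquad
\E\big[U^2\|X+Y\|^2-U\|V\|^2\big]=2aq_h+O(t_h^2).
\]
Since $a=m_h/2$, we obtain $m_{h+1}=m_h-(\tfrac74+3\sqrt2+o(1))m_h^3$. Hence
$m_h\asymp h^{-1/2}$.
\end{proof}

\end{document}
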